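\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exa}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
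\newtheorem{que}[prop]{Question}

\begin{document}

\title{Milnor's conjecture for real general linear groups\\ beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the mod $2$ homology of the discrete group $\GL_n(\R)$ coincides with that of $BO(n)$ in all degrees $d\leq 2n$, and similarly for $\SL_n(\R)$. This proves the $2$-primary part of Milnor's conjecture on Lie groups made discrete for these groups in twice the stable range, including degree four for $\SL_2(\R)$. With arbitrary finite coefficients, we obtain the conjecture for $\GL_n(\R)$ in degrees $d\leq 3n/2$.
\end{abstract}

\section{Introduction}

Let $G$ be a Lie group with finitely many components and $G^{\delta}$ the same group with the discrete topology. The cohomology of $BG^{\delta}$ is the ring of characteristic classes of flat $G$-bundles. With real coefficients it contains many secondary classes, which are invisible in topology. Milnor conjectured \cite{Mil} that with finite coefficients there are none: the map
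$$
H_d(BG^{\delta};\F_p)\longrightarrow H_d(BG;\F_p)
$$
should be bijective for all $d$ and all primes $p$. He proved that it is surjective, and that it is bijective for solvable groups. For the version over algebraically closed fields, due to Friedlander, and a motivic approach to it, see \cite{Mor}.

For $G=\GL_n(\R)$, Suslin proved the conjecture in the stable range $d\leq n$ \cite{Su1,Su2}. At odd primes, the stability theorem of Galatius, Kupers and Randal-Williams \cite[Theorem F(ii)]{GKR} extends this to $d\leq 3n/2$. At the prime $2$ no improvement of stability is possible, since $w_{n+1}$ is non-zero on $\GL_{n+1}(\R)^{\delta}$ and vanishes on $\GL_n(\R)^{\delta}$. So, in degrees above $n$, one has to deal with unstable homology. For $\SL_2(\R)$, degrees up to three are treated in \cite{PS,DPS}. As far as we know, degree four has been open at every prime.

Our main result, Theorem \ref{main}, says that
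$$
H_d(B\GL_n(\R)^{\delta};\F_2)\xrightarrow{\ \cong\ }H_d(BO(n);\F_2)\qquad\text{for all }n\text{ and all }d\leq 2n .
$$
Thus, in these degrees, every mod $2$ characteristic class of flat real vector bundles of rank $n$ is a polynomial in the Stiefel--Whitney classes. The same holds for $\SL_n(\R)$ (Corollary \ref{SL}). Together with the results at odd primes, this gives Milnor's conjecture for $\GL_n(\R)$, with all finite coefficients, for $d\leq 3n/2$ (Corollary \ref{all}). We do not prove the conjecture in higher degrees.

We use the framework of \cite{GKR}. There the groups $\GL_n$, for all $n$, are assembled into an $E_{\infty}$-algebra, whose $E_2$-homology is the homology of $\GL_n$ with coefficients in the {\it double Steinberg module} $\St\otimes\St$. The zeroth homology of this module is computed in \cite{GKR}. Our first step is to bound the first homology, over $\R$ and mod $2$: it has dimension at most one (Theorem \ref{H1}). We describe $\St\otimes\St$ inside a bar construction, following Miller, Patzt and Wilson \cite{MPW}. We use the generators of Charlton, Radchenko and Rudenko \cite{CRR} and the {\it decomposition relations} of Kupers, Rudenko and Sierra \cite{KRS}. The last two papers work with rational coefficients, so we prove what we need mod $2$. From the decomposition relations we derive a duplication formula, and deduce that the relevant cocycles are generically constant. In rank two, the use of distribution relations to prove divisibility goes back to Dupont and Sah \cite{DS}.

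This does not yet give the theorem. Call a homology class of the discrete group {\it exotic} if it vanishes in $BO(n)$. An exotic class of small rank and large degree might be carried into the range $d\leq 2n$ by repeated multiplication with the class $a_1$ of $-1$ in $H_1(\R^{\times};\F_2)$, which is not nilpotent. Our second step excludes this (Proposition \ref{torsion}). It rests on the isomorphism between $V\oplus V$, with $\Z/2$ exchanging the summands, and $V\oplus(V\otimes\mathrm{sign})$. This isomorphism underlies Priddy's computation of the homology operations for orthogonal groups \cite{Pr}.

Section \ref{two} is devoted to the double Steinberg module and its first homology. In Section \ref{three} we study exotic classes and prove the main theorem.

\section{The double Steinberg module}
\label{two}

From now on, chains and homology have coefficients in $\F_2$ unless stated otherwise, and the homology of a group means that of the discrete group.

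\subsection{Frames}

Let $V$ be a vector space of dimension $n$ over a field $K$. The Steinberg module $\St(V)$ is the subspace of $\F_2[\text{complete flags in }V]$ killed by all the maps $d_i$, $0<i<n$, where $d_i$ forgets the $i$-dimensional member of a flag.

A {\it frame} is a word $\ell_1|\cdots|\ell_n$ whose letters are lines with direct sum $V$. Its flag is $\ell_1\subset\ell_1+\ell_2\subset\cdots$. Its {\it apartment} $[\ell_1,\ldots,\ell_n]\in\St(V)$ is the sum of the flags of all its reorderings. For three distinct coplanar lines one has
\begin{equation}
\label{three-term}
[\ldots,\ell,\ell',\ldots]=[\ldots,\ell_0,\ell,\ldots]+[\ldots,\ell_0,\ell',\ldots].
\end{equation}
By the Solomon--Tits theorem, the apartments of the frames with a given flag $A_{\bullet}$ form a basis of $\St(V)$. These frames correspond to the flags $B_{\bullet}$ opposite to $A_{\bullet}$, by $\ell_i=A_i\cap B_{n-i+1}$. The coordinates of an element of $\St(V)$ in this basis are its coefficients at the flags $B_{\bullet}$.

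Let $M(V)$ be the space of linear combinations of frames whose coefficients $c$ satisfy
\begin{equation}
\label{int}
\sum_{\ell'\subset\Pi}c(\cdots|\ell|\ell'|\cdots)=\sum_{\ell'\subset\Pi}c(\cdots|\ell'|\ell|\cdots)
\end{equation}
for every pair of adjacent places, every choice of the remaining letters, every plane $\Pi$ and every line $\ell\subset\Pi$. We put $M(0)=\F_2$. The following is the mod $2$ form of a result of \cite{MPW}.

\begin{prop}
\label{frames}
There is a natural isomorphism $M(V)\cong\St(V)\otimes\St(V)$.
\end{prop}

\begin{proof}
Send a frame to the tensor product of its apartment and its flag. This identifies the span of frames with $\St(V)\otimes\F_2[\text{flags}]$, in which $\St(V)\otimes\St(V)$ is the common kernel of the maps $1\otimes d_i$.

Fix a flag lacking its $i$-dimensional member, and complete it by a subspace $A_i$. A frame whose flag refines the incomplete one is given by its letters $\ell_j$, $j\neq i,i+1$, a plane $\Pi$, and an ordered pair of distinct lines in $\Pi$. Put $\ell_{\Pi}=\Pi\cap A_i$. The apartments $[\ldots,\ell_{\Pi},\ell,\ldots]$, with $\ell\subset\Pi$, $\ell\neq\ell_{\Pi}$, form the basis attached to the completed flag. By (\ref{three-term}), the vanishing of the corresponding coordinate of $1\otimes d_i$ is condition (\ref{int}). The condition for $\ell=\ell_{\Pi}$ is the sum of the others.
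\end{proof}

If $V=V'\oplus V''$, the shuffle product of words gives a map $M(V')\otimes M(V'')\to M(V)$. Indeed, for $\Pi$ contained in $V'$ or $V''$, condition (\ref{int}) is inherited from a factor. For $\Pi=\ell'\oplus\ell''$, with $\ell'\subset V'$, $\ell''\subset V''$, the two orders of these letters have the same coefficient. This product is associative and commutative. An element of $M(V)$ is {\it decomposable} if it is a sum of products with $V',V''\neq0$.

For a basis $v=(v_1,\ldots,v_n)$ of $V$, put (cf.\ \cite{CRR})
$$
I[v]=[v_1,\ldots,v_n]\otimes[v_1,v_2-v_1,\ldots,v_n-v_{n-1}]\in M(V).
$$

\begin{prop}
\label{letters}
Every letter occurring in $I[v]$ is spanned by some $v_a$ or some $v_a-v_b$. Exactly one frame of $I[v]$ has all its letters of the first kind, namely $\la v_1\ra|\cdots|\la v_n\ra$.
\end{prop}

\begin{proof}
The letters have the form $A_i\cap B_{n-i+1}$. Here $B_{n-i+1}$ is spanned by some of the $v_a$, and $A_i$ is spanned by the vectors $v_j-v_{j-1}$, $j\in S$, where $|S|=i$ and $v_0=0$. Consider the graph on $\{0,\ldots,n\}$ with the edges $(j-1,j)$, $j\in S$. A vector lies in $A_i$ if and only if its coordinates have sum zero on each component not containing $0$. So the intersection of $A_i$ with a coordinate subspace is spanned by vectors $v_a$ and $v_a-v_b$.

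If all letters of a frame are of the first kind, then each $A_i$ is spanned by $i$ of the $v_a$, which forces $S=\{1,\ldots,i\}$. For this flag, $[v_1,\ldots,v_n]$ is itself an element of the Solomon--Tits basis.
\end{proof}

For a covector $h\neq0$ and $m\in M(V)$, let $S(m,h)$ be the finite set of bases $w$ such that $h(w_i)=1$ for all $i$ and the frame $\la w_1\ra|\cdots|\la w_n\ra$ occurs in $m$.

\begin{prop}
\label{structure}
Let $h\neq0$ be a covector. Then
$$
M(V)=\bigoplus_{(w,U)}I[w]\cdot M(U),
$$
where $w=(w_1,\ldots,w_r)$, $r\geq1$, are independent vectors with $h(w_i)=1$, and $U\subset\ker h$ is a complement to their span. Multiplication by $I[w]$ is injective on $M(U)$. For every $m\in M(V)$, the element $m-\sum_{w\in S(m,h)}I[w]$ is decomposable.
\end{prop}

\begin{proof}
Let $m\neq0$, and let $j<n$ be the least number of letters contained in $\ker h$ among the frames of $m$. Call the sum of the frames of $m$ with exactly $j$ such letters its lowest part.

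Consider any frame with $j$ such letters, and two adjacent letters $\ell_0\subset\ker h$, $\ell\not\subset\ker h$ in it. Apply (\ref{int}) to $\ell$ and $\Pi=\ell_0+\ell$. The terms with $\ell'\neq\ell_0$ vanish by the minimality of $j$. Hence exchanging $\ell_0$ and $\ell$ does not change the coefficient. So the lowest part is, in a unique way, a sum of shuffle products of words $\la w_1\ra|\cdots|\la w_{n-j}\ra$ with combinations $m_{w,U}$ of frames of subspaces $U\subset\ker h$. Condition (\ref{int}) in the last $j$ places shows that $m_{w,U}\in M(U)$.

Since $w_a-w_b\in\ker h$, Proposition \ref{letters} shows that this shuffle product is the lowest part of $I[w]\cdot m_{w,U}$. Subtracting these elements increases $j$, so they span $M(V)$. Comparison of lowest parts gives directness and injectivity. The last statement is the step $j=0$.
\end{proof}

Iterating, we get:

\begin{cor}
\label{span}
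For any covector $h$, possibly zero, $M(V)$ is spanned by products $I[w^1]\cdots I[w^s]$, where the $w^i$ together form a basis on which $h$ takes only the values $0$ and $1$.
\end{cor}

Let $e$ be the standard basis of $K^n$. We view $x\in K^n$ as the covector with $x(e_i)=x_i$. We write $x(w)=(x(w_1),\ldots,x(w_n))$ for a basis $w$, and $\one=(1,\ldots,1)$. For a scalar $f$ and $b\in K^n$, we write $f-b$ for $f\one-b$.

\begin{defi}
A function $\varphi$ from $K^n\setminus0$ to an $\F_2$-vector space satisfies the {\it decomposition relations} (cf.\ \cite{KRS}) if, for all $x,y$,
\begin{equation}
\label{dec}
\varphi(x)=\varphi(y)+\sum_{w\in S(I[e],y)}\varphi(x(w)).
\end{equation}
\end{defi}

By Proposition \ref{letters}, each entry of $x(w)$ in (\ref{dec}) has the form
\begin{equation}
\label{entries}
x_a/y_a\qquad\text{or}\qquad(x_a-x_b)/(y_a-y_b),
\end{equation}
with a non-zero denominator.

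\begin{exa}
For $n=2$ and general $y$, relation (\ref{dec}) has five terms:
$$
\varphi(x)=\varphi(y)+\varphi\Big(\frac{x_1}{y_1},\frac{x_2}{y_2}\Big)+\varphi\Big(\frac{x_2-x_1}{y_2-y_1},\frac{x_1}{y_1}\Big)+\varphi\Big(\frac{x_2-x_1}{y_2-y_1},\frac{x_2}{y_2}\Big).
$$
\end{exa}

\subsection{The symbol}

Let $F$ be a field, $E=F(t)$ and $W=(E^{\times}/F^{\times})\otimes\F_2$. We denote the class of $f$ in $W$ by $\{f\}$. The monic irreducible polynomials give a basis of $W$. Let $\Lambda$ be the quotient of $W^{\otimes n}$ by the shuffle products of tensors of positive length. The following solution of (\ref{dec}) will allow us to use these relations without knowing the sets $S(I[e],y)$ explicitly.

\begin{prop}
\label{symbol}
There is a function $\theta:E^n\setminus0\to\Lambda$ which satisfies the decomposition relations, vanishes on $F^n\setminus0$, and is such that
$$
\theta(f-b)=\{f-b_1\}\otimes\cdots\otimes\{f-b_n\}\qquad\text{for }f\in E\setminus F,\ b\in F^n .
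$$
\end{prop}

\begin{proof}
For an $E$-vector space $V$, take the multiplicative group of rational functions on $V^*$ generated by $E^{\times}$ and $V\setminus0$. Let $\Omega(V)$ be its quotient by $F^{\times}$ and squares. There is an exact sequence
$$
0\to W\to\Omega(V)\xrightarrow{\ \nu\ }\F_2[\text{lines in }V]\to0 .
$$
For each line $\ell$ we have the tame symbol
$$
\partial_{\ell}:\Omega(V)\otimes\Omega(V)\to\Omega(V/\ell),\qquad f\otimes g\mapsto\big(f^{\ord_{\ell}g}g^{-\ord_{\ell}f}\big)\big|_{\ell^{\perp}},
$$
which is symmetric since we work mod $2$.

Take $V=E^n$. Let $\mathcal B$ consist of the tensors over $\Omega(V)$ killed by every $\partial_{\ell}$, applied in any pair of adjacent places. It contains all tensors over $W$. It is closed under shuffle products, by the symmetry of $\partial_{\ell}$, and under contraction of the first places with a linear functional.

For independent vectors $v=(v_1,\ldots,v_r)$, replace the letters of $I[v]$ by the vectors $v_a$, $v_a-v_b$ spanning them. Signs do not matter, as $-1\in F^{\times}$. The resulting tensor $\wt I[v]$ lies in $\mathcal B$. Indeed, a plane $\Pi$ spanned by two of these vectors contains, up to sign, at most one more of them, which is then their sum or difference. So, if $\ell\subset\Pi$ is spanned by one of these vectors, all the others in $\Pi$ have the same image in $\Omega(V/\ell)$. The contribution of $\Pi$ to $\partial_{\ell}$ therefore vanishes by (\ref{int}).

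\begin{lem}
\label{constants}
If $\beta\in\mathcal B$ has length $n$ and $\nu^{\otimes n}(\beta)=0$, then $\beta$ is congruent to an element of $W^{\otimes n}$ modulo shuffle products of tensors of positive length.
\end{lem}

\begin{proof}
Choose a vector $\hat\ell$ on each line $\ell$. Together with a basis of $W$, whose elements we call constant letters, these vectors form a basis of $\Omega(V)$. Let $j$ be the least number of constant letters in a word of $\beta$. By assumption $j\geq1$, and if $j=n$ we are done.

Apply $\partial_{\ell}$ in two adjacent places, and consider the terms with $j-1$ constant letters in the other places. They come from words with at least one constant letter in the chosen places. For constant letters $u,u'$ we have $\partial_{\ell}(u\otimes\hat\ell)=u$, while $\partial_{\ell}(u\otimes u')=0$ and $\partial_{\ell}(u\otimes\hat\ell')=0$ for $\ell'\neq\ell$. It follows that the coefficient of a word with $j$ constant letters is unchanged when a constant letter is exchanged with an adjacent non-constant one.

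For a word $u$ of $j$ constant letters, let $\beta_u\in\mathcal B$ be the coefficient of $u$ in the first $j$ places of $\beta$. Subtract from $\beta$ the sum over $u$ of the shuffle products of $u$ and $\beta_u$. The result lies in $\mathcal B$, and all its words have more than $j$ constant letters. Now repeat.
\end{proof}

Call a linear retraction $r:\Omega(V)\to W$ {\it adapted} to a covector $x\neq0$ if $r(v)=\{x(v)\}$ whenever $x(v)\neq0$. Such retractions exist, and one may prescribe $r$ arbitrarily on one vector of each line in $\ker x$. Let $\theta(x)$ be the class of $r^{\otimes n}(\wt I[e])$ in $\Lambda$.

By Proposition \ref{structure} and Corollary \ref{span}, $I[e]-\sum_{w\in S(I[e],y)}I[w]$ is a sum of products of at least two elements $I[\,\cdot\,]$. Lifting all terms to $\mathcal B$ and using Lemma \ref{constants}, we find $\kappa_y\in W^{\otimes n}$ such that
\begin{equation}
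\label{kappa}
\wt I[e]\equiv\kappa_y+\sum_{w\in S(I[e],y)}\wt I[w]
\end{equation}
modulo shuffle products. Each word of $\wt I[w]$ contains one of the $w_a$, since its letters span $V$. So it is killed by any retraction adapted to $y$. Thus $\theta(y)$ is the class of $\kappa_y$, and does not depend on the retraction. Applying to (\ref{kappa}) a retraction adapted to $x$, we get (\ref{dec}).

If $x\in F^n$, we may choose $r$ to vanish on $F^n\setminus0$. If $x=f-b$, we may choose it to vanish on all $e_i-e_j$, and the formula follows from Proposition \ref{letters}.
\end{proof}

\subsection{The first homology over the reals}

Put $M_n=M(\R^n)$ and $\mathcal H_i(n)=H_i(\GL_n(\R);M_n)$. The products $M_j\otimes M_{n-j}\to M_n$ make the sum of these groups an associative and commutative algebra. By \cite[Theorem C]{GKR}, $\mathcal H_0(n)=\F_2$. Also $\mathcal H_1(1)=\R^{\times}\otimes\F_2=\F_2$.

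\begin{thm}
\label{H1}
For $n\geq2$, the group $\mathcal H_1(n)$ is spanned by products of classes of smaller rank. Consequently, $\dim\mathcal H_1(n)\leq1$ for all $n$.
\end{thm}

\begin{proof}
The first statement gives $\mathcal H_1(n)=\mathcal H_0(n-1)\cdot\mathcal H_1(1)$ by induction, and so implies the second. Let $n\geq 2$ and $G=\GL_n(\R)$. Let $\xi\in H^1(G;M_n^*)=\mathcal H_1(n)^*$ vanish on products. Represent $\xi$ by an affine space $\mathcal T$ over $M_n^*$ with a compatible action of $G$. We have to find a fixed point in $\mathcal T$.

Let $P$ be the stabiliser of a non-zero covector. It acts transitively on the pairs $(w,U)$ of Proposition \ref{structure} with given $\dim U$, with stabiliser $\GL(U)$. By Shapiro's lemma, the image of $H_1(P;M_n)$ in $\mathcal H_1(n)$ is spanned by products. So $P$ has a fixed point, and there is a $G$-equivariant map $s$ from non-zero covectors to $\mathcal T$. Put
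$$
c(h,h';m)=(s(h')-s(h))(m),\qquad\varphi(x)=c(\one,x;I[e]).
$$
The function $c$ is $G$-invariant and linear in $m$, and
$c(h,h'';m)=c(h,h';m)+c(h',h'';m)$.

Let $F\subset\R$ be the algebraic closure in $\R$ of a finitely generated subfield. Let $\tau,\tau'\in\R$ each be transcendental over $F$. They define $F$-embeddings $\iota,\iota'$ of $E=F(t)$ into $\R$. Let $\Delta=\iota^*c-\iota'^*c$. This is a $\GL_n(E)$-invariant function of two non-zero covectors on $E^n$ and an element of $M(E^n)$.

\begin{lem}
\label{products}
$\Delta(h,h';m)=0$ if $m$ is decomposable.
\end{lem}

\begin{proof}
By invariance, we may assume that $m=m'\cdot m''$ for the standard splitting $E^j\oplus E^{n-j}$. Let $L=\GL_j\times\GL_{n-j}$. By the K\"unneth formula, the image of $\xi$ in $H^1(L(\R);(M_j\otimes M_{n-j})^*)$ is zero. So the affine space obtained from $\mathcal T$ along $M_n^*\to(M_j\otimes M_{n-j})^*$ has a point fixed by $L(\R)$. Subtracting it from the image of $s(h)$, we get an $L(\R)$-invariant function $f$, linear in its second argument, such that over $\R$
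$$
c(h,h';m'\cdot m'')=f(h';m'\otimes m'')-f(h;m'\otimes m'').
$$
The function $\iota^*f-\iota'^*f$ is $L(E)$-invariant and vanishes on arguments defined over $\Q$. By Corollary \ref{span}, applied to both summands, $m'\otimes m''$ is a sum of elements $\mu$ such that the pair $(h,\mu)$ is $L(E)$-conjugate to a pair defined over $\Q$. So $\iota^*f=\iota'^*f$.
\end{proof}

For $x\in E^n\setminus0$, put
$$
\delta(x)=\Delta(\one,x;I[e])=\varphi(\iota x)-\varphi(\iota'x).
$$
Lemma \ref{products}, Proposition \ref{structure} and invariance give
\begin{equation}
\label{Delta}
\Delta(y,x;m)=\sum_{w\in S(m,y)}\delta(x(w)).
\end{equation}
In particular, $\delta$ satisfies the decomposition relations. It vanishes on $F^n\setminus0$.

Define a functional $\lambda$ on $W^{\otimes n}$ by
$$
\lambda(\{t-b_1\}\otimes\cdots\otimes\{t-b_n\})=\delta(t-b),
$$
and by zero on the basis words containing a non-linear polynomial. Apply (\ref{Delta}) with $y=\one$, $x=t-b$ and $m=I[e_1,\ldots,e_j]\cdot I[e_{j+1},\ldots,e_n]$. The left side vanishes, and $S(m,\one)$ consists of the shuffles of the two tuples. Hence $\lambda$ factors through $\Lambda$.

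\begin{lem}
\label{duplication}
The equality $\delta(x)=\lambda(\theta(x))$ holds in the following cases:
\begin{itemize}
\item[$(1)$] the entries of $x$ are polynomials of degree at most one;
\item[$(2)$] the entries of $tx$ are polynomials of degree at most one;
\item[$(3)$] $x=\pm(t^2-\alpha_1^2,\ldots,t^2-\alpha_n^2)$, with $\alpha_i\in F$.
\end{itemize}
\end{lem}

\begin{proof}
The difference $\psi=\delta-\lambda\circ\theta$ satisfies (\ref{dec}). It vanishes on $F^n\setminus0$ and on the vectors $t-b$.

(1) Let $x=z+ty$ with $z,y\in F^n$ and $y\neq0$. In (\ref{dec}) the bases $w$ are defined over $F$, and $x(w)=t\one+z(w)$. So $\psi(x)=0$.

(2) For $\mu\in E^{\times}$, relation (\ref{dec}) shows that $\psi(\mu y)-\psi(y)$ is a multiple of $\psi(\mu\one)$, and is equal to it if $y\in E^{\times}\one$. Taking $y=t\one$, we get $\psi(t^{-1}\one)=0$. So (2) follows from (1).

(3) In the same way, $\psi(-x)=\psi(x)$, so we take the sign $+$. Apply (\ref{dec}) with $y=t-\alpha$. By (\ref{entries}), the entries of each $x(w)$ have the form $t+\alpha_a$ or $\alpha_a+\alpha_b$. So (3) also follows from (1).
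\end{proof}

\begin{lem}
\label{lines}
For every $b\in F^n$, the value $\varphi(\sigma-b)$ is the same for all $\sigma\in\R$ transcendental over $F$.
\end{lem}

\begin{proof}
Let $b_-=\min b_i$ and $b_+=\max b_i$. The numbers $b_i-b_-$ are squares in $F$, so Lemma \ref{duplication}(3) applies to $x=(b_-+t^2)-b$. One of the factors of $\theta(x)$ is $\{t^2\}=0$. Hence $\delta(x)=0$, for any $\tau,\tau'$. This means that $\varphi(\sigma-b)$ is constant for transcendental $\sigma>b_-$. Using $x=(b_+-t^2)-b$, we see that it is constant for transcendental $\sigma<b_+$. If $b_-<b_+$, the two rays overlap, and the lemma holds for $b$.

It remains to treat $b\in F\one$. After translating $\sigma$, we may take $b=0$. Let $x=t^{-1}-(0,1,\ldots,1)$. As $n\geq2$, the case just proved gives $\delta(x)=0$. It also shows that $\lambda$ vanishes on every word containing two different letters. We have
$$
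\theta(x)=\{t\}\otimes(\{t\}+\{t-1\})^{\otimes(n-1)}.
$$
So Lemma \ref{duplication}(2) gives $0=\lambda(\{t\}^{\otimes n})=\varphi(\tau\one)-\varphi(\tau'\one)$.
\end{proof}

Let $m$, $z$ and $y\neq0$ be defined over $F$. By (\ref{Delta}) and Lemma \ref{lines}, $\Delta(y,z+ty;m)=0$. In other words,
\begin{equation}
\label{move}
c(z+\tau y,z+\tau'y;m)=0 .
\end{equation}

Now let $m\in M_n$, and let $K_m\subset\R$ be the finitely generated field over which its letters are defined. Call a covector {\it generic} for $m$ if its coordinates are algebraically independent over $K_m$. If $h$ and $h'$ are generic, then $c(h,h';m)=0$. Indeed, when all $2n$ coordinates are independent, we pass from $h$ to $h'$ changing one coordinate at a time, and use (\ref{move}), with $F$ the algebraic closure in $\R$ of the field generated by $K_m$ and the other $n-1$ coordinates. In general, we compare both covectors with a third one, which is possible since $\R$ has infinite transcendence degree.

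Thus $g(h)(m)=c(h_{\mathrm{gen}},h;m)$ does not depend on the generic covector $h_{\mathrm{gen}}$. One can choose $h_{\mathrm{gen}}$ generic over any given finitely generated field. Hence $g(h)$ is linear in $m$, and $g$ is $G$-equivariant. We have $g(h')-g(h)=s(h')-s(h)$. So the point $s(h)-g(h)\in\mathcal T$ does not depend on $h$, and is fixed by $G$.
\end{proof}

\begin{rem}
The ordering of $\R$ enters in Lemma \ref{lines}. A double cover of the line branched at $\infty$ and at the least of the $b_i$ can be chosen to have only real points over all the $b_i$. This has no analogue for cyclic covers of odd degree branched at real points, which is why our argument is limited to the prime $2$.
\end{rem}

\section{Exotic classes}
\label{three}

We work in the symmetric monoidal $\infty$-category of chain complexes over $\F_2$ with an additional non-negative grading, called {\it rank}. Block sum of matrices gives a map of augmented $E_{\infty}$-algebras
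$$
\bR=\bigoplus_{n\geq0}C_*(B\GL_n(\R)^{\delta})\longrightarrow\bT=\bigoplus_{n\geq0}C_*(B\GL_n(\R)).
$$
Recall that $H_*(\bT)=\bigoplus_nH_*(BO(n))=\F_2[a_0,a_1,\ldots]$, where $a_i$ has rank one and degree $i$. As $\R_{>0}$ is uniquely divisible, our map is an equivalence in rank one. So we may view the $a_i$ as elements of $H_*(\bR)$, and the map is surjective on homology. Multiplication by $a_0$ is stabilisation.

Let $\bJ$ be the fibre of $\bR\to\bT$. Its homology $J=\bigoplus J_{n,d}$, where $n$ is the rank and $d$ the degree, is the ideal of {\it exotic classes} in $H_*(\bR)$. It vanishes in ranks $0$ and $1$.

Suslin proved that $B\GL_{\infty}(\R)^{\delta}\to BO$ is an isomorphism on homology with finite coefficients \cite{Su2}, and that $H_d(\GL_n(\R))\to H_d(\GL_{n+1}(\R))$ is an isomorphism for $d\leq n$ \cite{Su1}. Therefore:
\begin{equation}
\label{Suslin}
\text{each element of $J$ is killed by a power of $a_0$,\quad and $J_{n,d}=0$ for $d\leq n$.}
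\end{equation}

\subsection{A vanishing line}

We say that a graded complex $X$ has {\it excess} $\geq\epsilon$ if $H_d(X_n)=0$ whenever $d<2n+\epsilon$. For an augmented $E_{\infty}$-algebra $A$ with $A_0=\F_2$, we denote by $\bar A$ its part of positive rank, and by $BA=\F_2\otimes_A\F_2$ its bar construction. This is the suspension in augmented $E_{\infty}$-algebras, so it preserves pushouts. The homology of $\overline{B^2A}$ is the $E_2$-homology of $\bar A$, shifted by two \cite{GKR0}.

We need the following results of \cite{GKR}; see Section 1.2 there. For an infinite field $K$, the homology of the twofold bar construction of $\bigoplus_nC_*(\GL_n(K);\Z)$, in rank $n$ and degree $2n+i$, is
$$
H_i(\GL_n(K);\St_{\Z}(K^n)\otimes\St_{\Z}(K^n)),
$$
where $\St_{\Z}$ is the integral Steinberg module. The groups with $i=0$ form the divided power algebra $\Gamma_{\Z}[x]$ on the class of rank one. By universal coefficients, Proposition \ref{frames} and Theorem \ref{H1}, it follows that $B^2\bR$ has excess $\geq0$, and that its homology in rank $n$ has dimension one in degree $2n$ and at most one in degree $2n+1$.

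Put $Q=\F_2\otimes_{\bR}\bT$. Any $\bR$-module $X$ is filtered by its submodules $X_{\geq m}$, and $\bR$ acts on the quotients $X_m$ through the augmentation. So $X\otimes_{\bR}\bT$ has a filtration with quotients $X_m\otimes Q$. In rank $n$, its first step is the map $X_n\to(X\otimes_{\bR}\bT)_n$. Thus
\begin{equation}
\label{filt}
(X\otimes_{\bR}\bJ)_n[1]\ \text{ is an iterated extension of the }\ X_m\otimes Q_{n-m},\quad m<n .
\end{equation}
Taking $X=\bR$, we get $Q_1=0$ and $Q_2=\bJ_2[1]$.

\begin{prop}
\label{Q}
$\bar Q$ has excess $\geq0$. If $J_{2,3}=0$, it has excess $\geq1$.
\end{prop}

\begin{proof}
The bar spectral sequences give $H_*(B\bT)$ as an exterior algebra on the suspensions of the $a_i$, and $H_*(B^2\bT)$ as the divided power algebra on classes $x_i$ of rank one and degree $i+2$. In both cases the bar length equals the rank on the second page, so there are no differentials or extension problems. In rank $n$, the homology of $B^2\bT$ has the following bases in degrees $2n$, $2n+1$ and $2n+2$:
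$$
\gamma_n(x_0);\qquad\gamma_{n-1}(x_0)x_1;\qquad\gamma_{n-1}(x_0)x_2,\ \ \gamma_{n-2}(x_0)\gamma_2(x_1).
$$

Consider the ring map $H_*(B^2\bR)\to H_*(B^2\bT)$. It is bijective in rank one. It is also bijective in rank $n$ and degree $2n$. To see this, compose it with the map induced by sending each $B\GL_n(\R)$ to a point. The twofold bar construction of the monoid of natural numbers is $\mathbb{CP}^{\infty}$. So, over $\Z$ and in these degrees, the composite is a ring endomorphism of $\Gamma_{\Z}[x]$ fixing $x$, hence the identity.

It follows that our map is surjective in degree $2n+1$, and so bijective, by the bound on the dimension. In degree $2n+2$ it is surjective for all $n$ as soon as $\gamma_2(x_1)$ is in the image. Let $C$ be the cofibre of $B^2\bR\to B^2\bT$. We have shown that $C$ has excess $\geq2$, and that it has excess $\geq3$ if $H_6(C_2)=0$.

We have $B^2Q=\F_2\otimes_{B^2\bR}B^2\bT$, so $\overline{B^2Q}=\F_2\otimes_{B^2\bR}C$. This is filtered with quotients $(\overline{B^2\bR})^{\otimes j}\otimes C[j]$, and so satisfies the same bound on the excess as $C$. Since $C$ and $\bar Q$ vanish in ranks below two, $C_2=(B^2Q)_2=Q_2[2]=\bJ_2[3]$. Thus $H_6(C_2)=J_{2,3}$. It remains to apply the following lemma twice.

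\begin{lem}
Let $\epsilon\geq0$. If $\overline{BA}$ has excess $\geq\epsilon+1$, then $\bar A$ has excess $\geq\epsilon$.
\end{lem}

\begin{proof}
Use induction on the rank $n$. The cofibre of $A_n[1]\to(BA)_n$ is an iterated extension of the complexes $A_{n_1}\otimes\cdots\otimes A_{n_j}[j]$ with $j\geq2$, $n_i>0$ and $\sum n_i=n$. Their homology lies in degrees $\geq2n+2\epsilon+2$. So that of $A_n[1]$ lies in degrees $\geq2n+\epsilon+1$.
\end{proof}

This proves the proposition.
\end{proof}

For an $\bR$-module $X$, denote by $X/a_i$ the cofibre of multiplication by $a_i$. Put
$$
\bJ'=\bJ/a_0,\qquad Z=\bJ'/a_1,\qquad J'_{n,d}=H_d(\bJ'_n).
$$
We have exact sequences of $H_*(\bR)$-modules
\begin{gather}
0\to(J/a_0J)_{n+1,d+1}\to J'_{n+1,d+1}\xrightarrow{\ \partial\ }J_{n,d}\xrightarrow{\ a_0\ }J_{n+1,d},\label{seq0}\\
H_{d+2}(Z_{n+1})\to J'_{n,d}\xrightarrow{\ a_1\ }J'_{n+1,d+1}\to H_{d+1}(Z_{n+1}).\label{seq1}
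\end{gather}

\begin{prop}
\label{inj}
$Z$ has excess $\geq0$. In particular, multiplication by $a_1$ is injective on $J'_{n,d}$ for $d<2n$.
\end{prop}

\begin{proof}
Let $Y=(\bR/a_0)/a_1$, so that $Z=Y\otimes_{\bR}\bJ$. The cofibre of $Z\to Y$ is $Y\otimes_{\bR}\bT$. Its homology is $\F_2[a_2,a_3,\ldots]$, so it has excess $\geq0$. In particular, $Y_0=\F_2$, and $Y_1$ has homology in degrees $\geq2$.

We first check that $J_{2,3}=0$. By (\ref{filt}), $Z_3[1]$ is an extension of $Q_3$ and $Y_1\otimes Q_2$. By the first part of Proposition \ref{Q}, both have homology in degrees $\geq6$. So $H_4(Z_3)=0$. Let $x\in J_{2,3}$. Then $a_0x\in J_{3,3}=0$, by (\ref{Suslin}). Hence $x=\partial y$ with $y\in J'_{3,4}$. By (\ref{seq1}), $y=a_1y'$ with $y'\in J'_{2,3}$. But $\partial y'\in J_{1,2}=0$, so $x=0$.

Therefore $\bar Q$ has excess $\geq1$. Suppose that $Y_m$ has homology in degrees $\geq2m$ for all $m<n$. By (\ref{filt}), $Z_n$ has homology in degrees $\geq2n$, and hence so does $Y_n$. We conclude by induction. The last statement follows from (\ref{seq1}).
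\end{proof}

\subsection{Twisting by a line bundle}

Let $\varepsilon_i$ be the generator of $H_i(\{\pm1\})$. For $x\in H_*(\GL_n(\R))$, let $D_i(x)$ be the image of $\varepsilon_i\times x$ under the multiplication $\{\pm1\}\times\GL_n(\R)\to\GL_n(\R)$. Put
$$
D(x)=\sum_{i\geq0}D_i(x)u^i,\qquad a(u)=\sum_{i\geq0}a_iu^i .
$$
The coproduct of $\varepsilon_i$ is $\sum_j\varepsilon_j\otimes\varepsilon_{i-j}$, so $D:H_*(\bR)\to H_*(\bR)[[u]]$ is a ring homomorphism. We have $D_0(x)=x$ and $D(a_0)=a(u)$. The same operations are defined on $H_*(\bT)$, so they preserve $J$.

\begin{prop}
\label{torsion}
\begin{itemize}
\item[$(1)$] Every element of $J/a_0J$ is killed by a power of $a_1$.
\item[$(2)$] Let $x\in J_{n,d}$. If $a_0x=0$ and $J_{n,j}=0$ for all $j<d$, then $a_1^{n+1}x=0$.
\end{itemize}
\end{prop}

\begin{proof}
(1) Let $x\in J$. By (\ref{Suslin}), $a_0^Nx=0$ for some power $N$ of $2$. Hence $a(u)^ND(x)=0$. Since $a(u)^N=\sum_i a_i^Nu^{iN}$, the coefficient of $u^N$ gives $a_1^Nx=a_0^ND_N(x)$.

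(2) By (\ref{Suslin}), we may assume that $d\geq n+1$. Let $G=\GL_n(\R)$. Let $P_i(x)$ be the image of $\varepsilon_i\times x$ under
$$
\{\pm1\}\times G\longrightarrow\GL_{2n}(\R),\qquad(\pm1,g)\mapsto\operatorname{diag}(g,\pm g),
$$
and put $P(x)=\sum_iP_i(x)u^i$. We compute $P(x)$ in two ways.

The map of coalgebras $H_*(G)\to H_*(BO(n))$ is injective in degrees below $d$ and kills $x$. So $x$ is primitive: its coproduct is $x\otimes a_0^n+a_0^n\otimes x$. Therefore
$$
P(x)=x\cdot a(u)^n+a_0^n\cdot D(x).
$$
As $a(u)D(x)=D(a_0x)=0$, we get
\begin{equation}
\label{P1}
a(u)P(x)=x\cdot a(u)^{n+1}.
\end{equation}

On the other hand, our homomorphism is conjugate to the one in which $G$ acts diagonally on $\R^n\oplus\R^n$ and $-1$ exchanges the summands. This factors through the wreath product $G\wr\{\pm1\}$. In the homology of the wreath product, the image of $\varepsilon_i\times x$ is given by the formula dual to the definition of the Steenrod squares \cite[Proposition 9.1]{May}:
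$$
\sum_{j\geq0}\varepsilon_{i-d+2j}\otimes\Sq^j_*x\otimes\Sq^j_*x ,
$$
where $\varepsilon_k=0$ for $k<0$. For $j>0$ we have $\Sq^j_*x\in J_{n,d-j}=0$. So $P_i(x)=0$ for $i<d$, and $P_d(x)=x^2$. As $a_0x=0$, it follows that
\begin{equation}
\label{P2}
a(u)P(x)\equiv0\pmod{u^{d+1}}.
\end{equation}

Again because $a_0x=0$, the coefficient of $u^{n+1}$ on the right side of (\ref{P1}) is $a_1^{n+1}x$. It vanishes by (\ref{P2}), since $n+1\leq d$.
\end{proof}

\subsection{Comparison with topology}

\begin{thm}
\label{main}
The map $H_d(B\GL_n(\R)^{\delta};\F_2)\to H_d(BO(n);\F_2)$ is bijective for all $n$ and all $d\leq2n$.
\end{thm}

\begin{proof}
Suppose that $J_{n,d}\neq0$ for some pair with $d\leq2n$, and choose such a pair with the least $d$. Take $0\neq x\in J_{n,d}$. By (\ref{Suslin}), after multiplying $x$ by a power of $a_0$ and increasing $n$, we may assume that $x\neq0$ and $a_0x=0$. By the choice of $d$, we have $J_{n,j}=0$ for $j<d$. So $a_1^{n+1}x=0$, by Proposition \ref{torsion}(2).

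By (\ref{seq0}), $x=\partial y$ for some $y\in J'_{n+1,d+1}$. The class $a_1^{n+1}y$ has zero boundary, so it lies in $J/a_0J$. By Proposition \ref{torsion}(1), $y$ is killed by a power of $a_1$. But $d+1<2(n+1)$, and multiplication by $a_1$ preserves the condition that the degree is less than twice the rank. So $y=0$, by Proposition \ref{inj}. This contradicts $x\neq0$.
\end{proof}

\begin{cor}
\label{SL}
Let $G$ be $\GL_n(\R)$ or $\SL_n(\R)$, and let $A$ be a finite abelian $2$-group. Then $H_d(BG^{\delta};A)\to H_d(BG;A)$ is bijective for $d\leq2n$.
\end{cor}

\begin{proof}
Since $H_*(\bR)\to H_*(\bT)$ is surjective, Theorem \ref{main} says that the mod $2$ homology of the pair $(B\GL_n(\R),B\GL_n(\R)^{\delta})$ vanishes in degrees $\leq2n+1$. The same then holds for any local system which is an iterated extension of copies of $\F_2$. This applies to $A$, and to $A\otimes\Z[\pi_0\GL_n(\R)]$. The latter computes the homology of the corresponding pair for the identity component $\SL_n(\R)\times\R_{>0}$. The factor $\R_{>0}$ does not affect homology with finite coefficients, in either topology.
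\end{proof}

\begin{exa}
For $d=0,1,2,3,4$, the groups $H^d(B\SL_2(\R)^{\delta};\F_2)$ are $\F_2$, $0$, $\F_2$, $0$, $\F_2$. They are generated by the powers of the Euler class.
\end{exa}

\begin{cor}
\label{all}
For every prime $p$, the map $H_d(B\GL_n(\R)^{\delta};\F_p)\to H_d(BO(n);\F_p)$ is bijective for $d\leq3n/2$. The same holds with any finite abelian group of coefficients.
\end{cor}

\begin{proof}
For $p=2$ this is contained in Theorem \ref{main}. Let $p$ be odd. By \cite[Theorem F(ii)]{GKR}, if $K$ is an infinite field with $K^{\times}\otimes\F_p=0$, then $H_j(\GL_N(K),\GL_{N-1}(K);\F_p)=0$ for $j<3N/2$. This applies to $K=\R$. Hence $H_d(\GL_n(\R);\F_p)\to H_d(\GL_{\infty}(\R);\F_p)$ is bijective for $d\leq3n/2$, and our map is injective by \cite{Su2}. It is surjective in all degrees by \cite{Mil}. So the relative homology vanishes in degrees $\leq\lfloor3n/2\rfloor+1$ for all $p$, and hence for all finite coefficients.
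\end{proof}

Our arguments leave the following cases open.

\begin{que}
\begin{itemize}
\item[$(1)$] Does $H_1(\GL_n(\R);\St_{\Z}\otimes\St_{\Z}\otimes\F_p)$ vanish for odd primes $p$?
\item[$(2)$] Is $H_5(B\SL_2(\R)^{\delta};\F_2)=0$?
\end{itemize}
\end{que}

\end{document}
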